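\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\B}{\mathsf B}
\newcommand{\h}{\mathsf h}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}

\title{\bf Local limits of random maps in any genus:\\ entropy and large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We count, up to subexponential factors, the bipartite maps of given size and genus that locally resemble a given random infinite map. This yields a large deviation principle for the local structure of uniform maps, from the planar case to the high genus regime, with or without prescribed face degrees. The entropy of a random map of the plane is the Bordenave--Caputo entropy of a marked free uniform spanning forest minus a tree entropy in the sense of Lyons. As a consequence, every local interaction has a free energy, and a generic one has a local limit.
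\end{abstract}

\section{Introduction}

The local geometry of random maps with genus proportional to their size is known in several models. After the unicellular case~\cite{ACCR13}, Budzinski and Louf~\cite{BL19} proved that uniform triangulations converge to the hyperbolic deformations~\cite{Cur16} of the UIPT~\cite{AS03}. They treated bipartite maps with prescribed face degrees in~\cite{BL22}, under a moment assumption which was removed by Budzinski~\cite{Bud24}. Further work deals with boundaries~\cite{Lio26a} and distances~\cite{BCL23,Lio26b}.

All these results concern the typical behaviour of solvable models. In~\cite{BL19,BL22,Bud24}, planarity of the limit comes from exact recursions~\cite{GJ08,Lou21}, and the limit is identified by a Markov property which only sees the length of a boundary. Both tools are lost if one also weights the vertex degrees, or couples the map to a general spin system. For sparse random graphs there is a theory that needs no solvability: Bordenave and Caputo~\cite{BC15} count the graphs which locally resemble a given unimodular tree. We solve the corresponding problem for maps.

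We view a bipartite map with edge set $E$ as a transitive pair $(a,b)$ of permutations of $E$. The cycles of $a$, $b$ and $ab$ are the black vertices, the white vertices and the faces. Each edge also carries a \emph{spin} in a fixed finite set, which may be a singleton. Let $\Omega$ be the space of such maps, finite or infinite, rooted at an edge. Two of them are close if they agree on all edges reached from the root by words of bounded length in $a^{\pm1},b^{\pm1}$. Infinite degrees are allowed, so $\Omega$ is compact. When the limit has finite vertex and face degrees, convergence in $\Omega$ implies the usual local convergence.

Let $\cP$ be the compact set of probability measures on $\Omega$ which are \emph{invariant} (or unimodular), i.e.\ preserved when the root is moved by $a$ or by $b$. A finite map $M$ has an \emph{empirical law} $\pi_M\in\cP$, obtained by choosing the root uniformly. If $\ell_a,\ell_b,\ell_{ab}\in[1,\infty]$ are the lengths of the three cycles through the root, we set
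\[
\theta(\mu)=\frac12\,\E_\mu\left[1-\frac1{\ell_a}-\frac1{\ell_b}-\frac1{\ell_{ab}}\right],\qquad \cP_\theta=\{\mu\in\cP:\theta(\mu)=\theta\}.
\]
The function $\theta(\cdot)$ is continuous, and $\theta(\pi_M)=(g-1)/n$ if $M$ has $n$ edges and genus $g$. For $\mathcal A\subset\cP$, let $N_{n,g}(\mathcal A)$ be the number of rooted maps $M$ with $n$ edges and genus $g$ such that $\pi_M\in\mathcal A$.

\begin{thm}\label{thm_main}
There is an upper semicontinuous function $\Sigma:\cP\to[-\infty,+\infty)$ with the following property. Let $0\le\theta<\frac12$, and let $(g_n)$ be any sequence with $g_n/n\to\theta$. Then, for every open set $O\subset\cP$ and every closed set $F\subset\cP$,
\[
\liminf_{n\to\infty}\frac1n\log\frac{N_{n,g_n}(O)}{n^{2g_n}}\ge\sup_{O\cap\cP_\theta}\Sigma,
\qquad
\limsup_{n\to\infty}\frac1n\log\frac{N_{n,g_n}(F)}{n^{2g_n}}\le\sup_{F\cap\cP_\theta}\Sigma .
\]
Moreover, $\Sigma(\mu)=-\infty$ unless $\mu$ is supported on infinite planar maps.
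\end{thm}

Thus the empirical law of a uniform map with $n$ edges and genus $g_n$ satisfies a large deviation principle at speed $n$, with rate function $\max_{\cP_\theta}\Sigma-\Sigma$ on $\cP_\theta$. The sequence $g_n=0$ is allowed, and we are not aware of an earlier result even in that case.

\paragraph{The entropy.}
We call $\Sigma(\mu)$ the \emph{entropy} of $\mu$. A formula valid for every law on infinite maps is given in~\eqref{eq_general} below. It is simplest for \emph{maps of the plane}, i.e.\ maps with finite degrees whose underlying surface is $\R^2$. The \emph{radial graph} of such a map has one vertex for each vertex and each face, and one edge for each corner. Cut the dual of the radial graph along the wired uniform spanning forest of the radial graph. What remains is a tree, namely the free uniform spanning forest of the dual, and the cuts are recorded by parentheses along its contours. Let $\nu_\mu$ be the law of this marked tree.

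\begin{thm}\label{thm_formula}
If $\mu\in\cP$ is supported on maps of the plane, then
\[
\Sigma(\mu)=\B(\nu_\mu)-\h(\mu).
\]
Here $\B$ is the entropy of marked trees of~\cite{BC15}, and $\h(\mu)$ is the tree entropy~\cite{Lyo05} of the radial graph, normalized as in~\eqref{eq_B} and~\eqref{eq_h}.
\end{thm}

\paragraph{Prescribed degrees.}
The same function $\Sigma$ governs the model of~\cite{BL22,Bud24}, under the assumptions of~\cite{Bud24}.

\begin{thm}\label{thm_faces}
Let $\mathbf f=(f_j)_{j\ge1}$ and $g$ vary along a sequence such that $n=\sum_j jf_j\to\infty$, $f_j/n\to\alpha_j$ for all $j$, and $g/n\to\theta$. Assume that $\sum_j j\alpha_j=1$ and $0\le\theta<\frac12\sum_j(j-1)\alpha_j$. Then the two bounds of Theorem~\ref{thm_main} hold for the maps of genus $g$ with exactly $f_j$ faces of degree $2j$, with $\cP_\theta$ replaced by
\[
\cP_{\theta,\alpha}=\{\mu\in\cP_\theta:\ \mu(\ell_{ab}=j)=j\alpha_j\text{ for all }j\ge1\}.
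\]
\end{thm}

Without spins, the empirical law of a uniform such map converges in probability to the law of an infinite Boltzmann map $\MM_{\mathbf q}$, by~\cite[Theorem 2]{Bud24}. This law therefore maximizes $\Sigma$ on $\cP_{\theta,\alpha}$, and the number of maps is $n^{2g}\exp(n\Sigma(\MM_{\mathbf q})+o(n))$, which is the form conjectured in~\cite{BL22}.

One can now prescribe the vertex degrees as well. Consider the maps of genus $g_n$ whose numbers of black vertices, white vertices and faces of each degree at most $1/\eps$ are within $\eps n$ of given proportions. Their number is a sum of Hurwitz numbers with three ramification profiles. By Theorem~\ref{thm_main}, after division by $n^{2g_n}$ it has an exponential growth rate as $n\to\infty$ and then $\eps\to0$. This rate is the supremum of $\Sigma$ over the laws of $\cP_\theta$ with these proportions.

\paragraph{Local interactions.}
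Let $\Phi:\Omega\to\R$ be continuous. Examples include weights on finite patterns, weights $w_j=e^{o(j)}$ on the vertices and faces of degree $j$, and finite range interactions between the spins. Give a rooted map $M$ the weight $\exp\sum_{x\in E}\Phi(M,x)$. Let $Z_n(\Phi)$ be the total weight of the maps with $n$ edges and genus $g_n$, and let $M_n^\Phi$ be one of them, chosen proportionally to its weight.

\begin{thm}\label{thm_gibbs}
Assume $g_n/n\to\theta\in[0,\frac12)$.
\begin{enumerate}
\item For every $\Phi\in C(\Omega)$,
\[
\frac1n\log\frac{Z_n(\Phi)}{n^{2g_n}}\xrightarrow[n\to\infty]{}P(\Phi):=\max_{\mu\in\cP_\theta}\left(\Sigma(\mu)+\int\Phi\,\mathrm d\mu\right)\in\R .
\]
The empirical law of $M_n^\Phi$ lies in any given neighbourhood of the set of maximizers, except with exponentially small probability.
\item For all $\Phi$ in a dense $G_\delta$ subset of $C(\Omega)$, the maximizer is unique and is supported on infinite planar maps with finite vertex and face degrees. In particular, $M_n^\Phi$ converges in distribution for the usual local topology.
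\end{enumerate}
\end{thm}

We do not give a criterion for uniqueness of the maximizer for a given $\Phi$, and all our counts are only precise up to a factor $e^{o(n)}$.

\paragraph{Sketch of the proof.}
A map with a spanning tree is encoded by a one-face map and a system of parentheses, as in~\cite{Mul67,WL72}. The number of spanning trees is a local quantity at the exponential scale~\cite{Lyo05}. Marked graphs with few short cycles can be counted by the method of~\cite{BC15,Bow10}. Our task is to pass between maps and such marked graphs at a cost $e^{o(n)}$.

One-ended dual forests were used in~\cite{AHNR18,CGMT21} to prove soficity and treeability in the planar setting. For counting we need more, since an uncontrolled change of $\eps n$ edges may cost a factor $n^{\eps n}$, and since the genus must be reached exactly. The main step is Lemma~\ref{lem_surgery}. It shows that every spanning tree of every map can be slightly modified so that the encoding becomes local. The remaining long-range gluings form a small map, whose genus accounts for the missing power of $n$ (Lemma~\ref{lem_stars}).

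\section{Notation}

\paragraph{Ribbon graphs.}
From now on, the elements of $E$ are called \emph{cells}, and $a,b$ may be injective \emph{partial} maps of $E$. A cell $x$ has four \emph{sides}, in the cyclic order
\[
(x,a^{-1}),\quad(x,a),\quad(x,b^{-1}),\quad(x,b).
\]
If $s(x)$ is defined, the sides $(x,s)$ and $(s(x),s^{-1})$ are glued and form a \emph{link}. A side that is not glued is a \emph{bud}. Cells and links form a ribbon graph $G$ with degrees at most $4$. Distances, components and trees refer to $G$.

The \emph{contour permutation} sends a glued side to the side following its partner, and a bud to the side following it. Its orbits are the \emph{contours}, and $|v|$ is the number of sides of a contour $v$. The dual graph $G^*$ has the contours as vertices and the links as edges. The genus of a finite component is defined by
\[
\#\text{cells}-\#\text{links}+\#\text{contours}=2-2g .
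\]
Cutting a link merges two contours if its sides lie on different contours, and splits a contour otherwise. Gluing two buds of the same contour splits it and preserves the genus. We say that $G$ is \emph{planar} if its finite connected subgraphs have genus $0$.

A map is the case without buds. Its contours correspond to its vertices and faces, $G^*$ is its radial graph, and $G$ has the same genus as the map. A rooted map with $n$ cells corresponds to $(n-1)!$ maps on $[n]=\{1,\dots,n\}$.

\paragraph{Codes.}
A \emph{code} $U$ is a structure as above, with a spin on each cell, in which each bud is marked as an opening parenthesis, a closing parenthesis or a star. We write $m(U)$ for its number of links. Along each contour, we match parentheses by repeatedly erasing an opening one followed by a closing one, ignoring all other sides. The \emph{range} of a matched pair is the number of contour steps from the opening bud to the closing bud. The pair is \emph{compatible} if its buds have the form $(x,s),(y,s^{-1})$. A code is \emph{proper} if every parenthesis belongs to a compatible pair.

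Let $U^\ell$ be obtained by gluing the compatible pairs of range at most $\ell$ and turning all other buds into stars. We call $\overline U=U^\infty$ the \emph{closure} of $U$. Matched pairs do not cross, so these operations preserve the components and their genera.

Parentheses encode rooted spanning forests of $G^*$ as follows. Cut the links of such a forest. For each of them, mark the side on the parent contour as opening and the side on the child contour as closing. These two buds are then matched, and their range is the total length of the child and its descendants. Conversely, the links created in $U^\ell$ form a rooted spanning forest of its dual graph, with one root for each contour of $U$. The same marking applies to a forest of one-ended trees oriented towards their ends, provided the contours of $G$ are finite.

\paragraph{Invariant laws.}
Rooted connected codes form a compact space for the topology of balls. A law on this space is \emph{invariant} if, for $s\in\{a,b\}$, moving the root by $s$ sends its restriction to $\{s(\text{root})\text{ is defined}\}$ onto its restriction to $\{s^{-1}(\text{root})\text{ is defined}\}$. The set $\cC\supset\cP$ of invariant laws is compact. For a finite code $U$, connected or not, $\pi_U\in\cC$ is the law of the component of a uniform cell.

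Since degrees are bounded, changing or adding $\eps n$ cells and links in a code with $n$ cells changes the law of the ball of radius $r$ by at most $C_r\eps$ in total variation. We will use this without further mention.

We write $\overline\nu$ for the image of $\nu$ under closure. We call $\nu\in\cC$ \emph{admissible} if it is supported on proper codes that are trees. It is \emph{bounded} if moreover these trees have bounded size.

\paragraph{Entropy of marked trees.}
The \emph{$r$-type} of a cell is the ball of radius $r$ around it in the universal cover of $G$, with the spins and all the buds of its cells. Let $d(i)$ be the number of glued sides at the centre of a type $i$. For $\nu\in\cC$, let $p$ be the law of the $r$-type of the root. For $s\in\{a,b\}$, let $q_s(i,j)$ be the probability that the root has type $i$ and that its image by $s$ exists and has type $j$. With $H(t)=-t\log t$, we set
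\begin{equation}\label{eq_B}
\B_r(\nu)=1+\sum_{s,i,j}\big(H(q_s(i,j))-q_s(i,j)\big)-\sum_i(d(i)-1)H(p(i)),
\qquad \B(\nu)=\inf_r\B_r(\nu)
\end{equation}
if $\nu$ is supported on trees, and $\B(\nu)=-\infty$ otherwise. The function $\B$ is upper semicontinuous.

\paragraph{Tree entropy.}
For a finite contour $v$ of a map, let $p_k(v)$ be the $k$-step return probability to $v$ of the simple random walk on $G^*$, killed on infinite contours. For $\mu\in\cP$ and $\eta\ge0$, we set
\begin{equation}\label{eq_h}
\h_\eta(\mu)=\E_\mu\sum_v\frac1{|v|}\left(\log\big((1+\eta)|v|\big)-\sum_{k\ge1}\frac{p_k(v)}{k(1+\eta)^k}\right),\qquad \h=\h_0 .
\end{equation}
Here $v$ runs over the contours of the four sides of the root cell, with multiplicity, and infinite contours contribute $0$. We have $\h_\eta\downarrow\h$ as $\eta\downarrow0$. If $\mu$ is supported on infinite maps, then $\h(\mu)$ is finite, by the standard bound $p_k(v)\le C|v|/\sqrt k$ on infinite connected graphs. (To handle the killing, replace each edge leading to an infinite contour by a ray.)

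\paragraph{Two elementary bounds.}
The number of rooted maps, bipartite or not, with $k$ edges and genus $j$ is at most
\begin{equation}\label{eq_crude}
C^kk^{2j}.
\end{equation}
Indeed, choose a spanning tree and a dual spanning tree avoiding it, which leaves $2j$ other edges. The map is determined by a plane tree with half-edges attached, a pairing of $4j$ of these half-edges, and a parenthesis word.

In the other direction, for $k\ge2j+1$ there are at least $(2j)!/(j+1)$ rooted bipartite maps with one face, $k$ edges and genus $j$. This is the exact number when $k=2j+1$~\cite{Boc80}, and one can add a pendant path at the root.

\paragraph{Connected sums.}
Take $c$ disjoint finite maps, one cell in each, and a cyclic permutation $\gamma$ of these $c$ cells. Replacing $a$ by $a\gamma$ merges $c$ black vertices and $c$ faces. The result is a connected map whose genus is the sum of the genera. Since $\gamma$ is the first return map of $a\gamma$ on the chosen cells, the operation can be undone if we know the \emph{set} of these cells.

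In particular, suppose that
\begin{equation}\label{eq_padcond}
0\le2(g-g')<n-n'\le\delta n .
\end{equation}
We can \emph{pad} a rooted map with $n'$ cells and genus $g'$ by taking its sum with a one-face map with $n-n'$ cells and genus $g-g'$. Each result is obtained at most $n$ times. By the lower bound above and Stirling's formula, for $n$ large, padding a family of $N'$ maps produces $N$ maps with
\begin{equation}\label{eq_pad}
\frac{N}{n^{2g}}\ge e^{-\kappa(\delta)n}\frac{N'}{(n')^{2g'}} .
\end{equation}
Here and below, $\kappa(\delta)$ is a quantity that tends to $0$ with $\delta$.

\section{Setup}

We define
\[
\Sigma(\mu)=\inf_{\cU}\ \limsup_{n\to\infty}\ \max_g\ \frac1n\log\frac{N_{n,g}(\cU)}{n^{2g}},
\]
where $\cU$ runs over the open neighbourhoods of $\mu$. This function is upper semicontinuous, and it is bounded above by~\eqref{eq_crude}. The maps we count are connected, so $\Sigma(\mu)=-\infty$ if $\mu$ charges finite maps. What has to be proved is that this growth rate is attained for all large sizes and for any prescribed genus sequence. This will follow from two propositions.

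\begin{prop}\label{prop_decode}
Let $\mu\in\cP$ be supported on infinite maps, let $\cU$ be a neighbourhood of $\mu$ in $\cP$, and let $\delta>0$. There is a neighbourhood $\cV$ of $\mu$ in $\cC$ with the following property. For every admissible $\nu$ with $\overline\nu\in\cV$, there is an integer $q\ge1$ such that, for every large multiple $n$ of $q$ and some $g=g(n)$,
\[
N_{n,g}(\cU)\ge n^{2g}\,e^{n(\B(\nu)-\h(\mu)-\delta)} .
\]
If $\nu$ is bounded, we can take $g=0$.
\end{prop}

\begin{prop}\label{prop_encode}
Assume $\Sigma(\mu)>-\infty$. For every neighbourhood $\cV$ of $\mu$ in $\cC$ and every $\delta>0$, there is an admissible $\nu$ such that
\[
\overline\nu\in\cV\qquad\text{and}\qquad\B(\nu)\ge\Sigma(\mu)+\h(\mu)-\delta .
\]
If $\theta(\mu)=0$, we can take $\nu$ bounded.
\end{prop}

Together they show that, for every $\mu$ supported on infinite maps,
\begin{equation}\label{eq_general}
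\Sigma(\mu)=\inf_{\cV\ni\mu}\ \sup\{\B(\nu):\ \nu\text{ admissible},\ \overline\nu\in\cV\}-\h(\mu).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_main} using Propositions~\ref{prop_decode} and~\ref{prop_encode}]
A law outside $\cP_\theta$ has a neighbourhood $\cU$ with $N_{n,g_n}(\cU)=0$ for $n$ large. The upper bound then follows from the definition of $\Sigma$ and the compactness of $F$. The closure of a tree is planar, and planarity is a closed condition, so the last claim follows from Proposition~\ref{prop_encode}.

For the lower bound, let $\mu\in O\cap\cP_\theta$ with $\Sigma(\mu)>-\infty$, and let $\delta$ be small. Choose a neighbourhood $\cU$ of $\mu$ on which $|\theta(\cdot)-\theta|<\delta^2$. We also require that padding a map with empirical law in $\cU$ by a proportion at most $2\delta$ of new cells gives an empirical law in $O$. By the two propositions, there are $n'=(1-\delta)n+O(1)$ and $g'$ such that
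\[
N_{n',g'}(\cU)\ge(n')^{2g'}e^{n'(\Sigma(\mu)-2\delta)},
\]
with $g'=0$ if $\theta=0$.

If $\theta>0$, then $|g_n-g'-\theta\delta n|\le2\delta^2n$ for $n$ large. If $\theta=0$, then $g_n-g'=g_n=o(n)$. Since $2\theta<1$, in both cases~\eqref{eq_padcond} holds for $g=g_n$, with $2\delta$ in place of $\delta$. We apply~\eqref{eq_pad} and let $\delta\to0$.
\end{proof}

\section{Counting codes and spanning trees}

This section contains the two counting tools. The first is the estimate of Bordenave and Caputo~\cite{BC15} in our setting; see also~\cite{Bow10} for permutations and~\cite{DA19} for marked graphs. For $\mathcal A\subset\cC$, let
\[
W_n(\mathcal A)=\frac1{n!}\sum_{U:\ \pi_U\in\mathcal A}n^{\,n-m(U)},
\]
where the sum is over all codes on $[n]$, connected or not.

\begin{lem}\label{lem_codes}
\begin{enumerate}
\item If $\cK\subset\cC$ is closed, then $\limsup_n\frac1n\log W_n(\cK)\le\sup_{\cK}\B$.
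\item Let $\cW$ be a neighbourhood of $\nu\in\cC$, and let $\delta>0$. There is $q\geq 1$ such that $W_n(\cW)\ge e^{n(\B(\nu)-\delta)}$ for all large multiples $n$ of $q$. If $\nu$ is supported on trees of bounded size, this still holds when the sum is restricted to forests.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the ball of radius $r$ contains a cycle for at least $\eps n$ cells of a code $U$. Then $U$ has $k=\lceil cn\rceil$ disjoint cycles of length at most $2r+1$, where $c=c(r,\eps)>0$. Remove one link from each. Every removed link is recovered from its origin and a word of bounded length, and there are at most $C^nn^{m-k}$ codes with $m-k$ links. So these codes contribute at most $C^nn^{-k}$ to $W_n$, which is smaller than any exponential. In particular, a law not supported on trees has a neighbourhood on which $\frac1n\log W_n\to-\infty$.

Now fix $r$. The statistics $(p,q_a,q_b)$ of an invariant law satisfy linear constraints. The first marginal of $q_s$ is the restriction of $p$ to the types whose side $s$ is glued, and the second is its restriction to the types whose side $s^{-1}$ is glued. Consider a solution with entries in $\frac1n\mathbb Z_{\ge0}$. The number of ways to assign types to $[n]$ and choose the links with these frequencies is
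\[
\frac{n!}{\prod_i(np(i))!}\prod_{s\in\{a,b\}}\frac{\prod_i(np(i))!^{\,\mathbf 1\{s\text{ glued in }i\}}\ \prod_j(np(j))!^{\,\mathbf 1\{s^{-1}\text{ glued in }j\}}}{\prod_{i,j}(nq_s(i,j))!}.
\]
After multiplication by $n^{n-m}/n!$, this is $\exp(n\B_r+O(\log n))$ by Stirling's formula. A code is determined by its links and types, and there are polynomially many possible statistics. Hence $\limsup_n\frac1n\log W_n$ is at most $\B_r(\nu)+\delta$ on a small neighbourhood of $\nu$. The first item follows by compactness.

For the second item, we may assume that $\nu$ is supported on trees. Take $r$ large, and a rational solution of the constraints which is close to the statistics of $\nu$ and has the same support. In each structure counted above, the types assigned to the two ends of a link are consistent with each other. By induction on the radius, the assigned types are therefore the true $r$-types of a code, and distinct structures give distinct codes. After discarding the codes with many short cycles, the remaining ones have their empirical law in $\cW$. If the trees of $\nu$ have at most $r$ cells, every component has a finite universal cover, and so is a tree.
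\end{proof}

The second tool adapts~\cite{Lyo05} to possibly infinite degrees. For a finite connected map $M$, let $\tau(M)$ be the number of spanning trees of $G^*$.

\begin{lem}\label{lem_trees}
Let $0<\eta\le1$. The function $\h_\eta$ is continuous on $\cP$. If $M$ is a disjoint union of maps with $n$ cells in total, then $G^*$ has at most $\eta^{-k}e^{n\h_\eta(\pi_M)}$ rooted spanning forests with at most $k$ roots. If $M$ is connected, then
\[
\tau(M)\ge e^{n(\h_\eta(\pi_M)-6\sqrt\eta)} .
\]
In particular, if $\mu$ is supported on infinite maps and $\delta>0$, then $\tau(M)\ge e^{n(\h(\mu)-\delta)}$ whenever $\pi_M$ is close enough to $\mu$.
\end{lem}

\begin{proof}
By reversibility, the walk started from $u$ is at $v$ at a given time with probability at most $|v|/|u|$. So the trajectories meeting a contour longer than $K$ contribute at most $k/K$ to $p_k(v)/|v|$. The other trajectories can be read in a ball of bounded radius. Thus the integrand in~\eqref{eq_h} is a uniform limit of local functions, which gives continuity.

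Let $\Delta$ and $D$ be the Laplacian and the degree matrix of $G^*$. Expanding the logarithm of the determinant and using the matrix-forest theorem, we get
\[
e^{n\h_\eta(\pi_M)}=\det(\Delta+\eta D)=\sum_{F}\ \prod_{v\text{ root of }F}\eta|v|,
\]
where $F$ runs over the rooted spanning forests. This gives the bound on forests.

If $M$ is connected, a spanning forest with $k$ trees is obtained by deleting $k-1$ links from some spanning tree. The contour lengths add up to $4n$, so the sum over the choices of roots is at most $(4\eta n/k)^k$. Hence
\[
\det(\Delta+\eta D)\le\tau(M)\sum_{k\ge1}\binom{2n}{k-1}\left(\frac{4\eta n}k\right)^k\le\tau(M)\sum_{k\ge1}\frac{(8\eta n^2)^k}{k!^2}\le\tau(M)\,e^{6\sqrt\eta\,n}.\qedhere
\]
\end{proof}

\section{From codes to maps}

We now close the codes provided by Lemma~\ref{lem_codes}. They may have linearly many components. The number of ways to connect these components will make up for the corresponding loss in the power of $n$.

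\begin{proof}[Proof of Proposition~\ref{prop_decode}]
Choose $\eta\in(0,1]$, and shrink $\cU$, so that $\h_\eta<\h(\mu)+\delta$ on $\cU$. Let $\eps>0$ be small in terms of $\delta,\eta$ and $\cU$. The mean number of buds at the root and the mean inverse size of the component of the root are continuous on $\cC$ and vanish at $\mu$. Choose an open neighbourhood $\cV$ of $\mu$ on which both are less than $\eps$. We also ask that a union of maps on $[n]$ has its empirical law in $\cU$ as soon as it differs on at most $4\eps n$ sides from a code with empirical law in $\cV$.

Let $\nu$ be admissible with $\overline\nu\in\cV$. For $\ell$ large, the law of $U^\ell$ under $\nu$ also lies in $\cV$. The map $U\mapsto U^\ell$ is continuous. Moreover, a finite tree has one contour, and an infinite tree has no finite contour. So there is a neighbourhood $\cW$ of $\nu$ such that every code $U$ on $[n]$ with $\pi_U\in\cW$ has at most $\eps n$ contours and satisfies $\pi_{U^\ell}\in\cV$. In particular, $U^\ell$ has at most $\eps n$ stars and $c\le\eps n$ components.

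Fix such a code $U$. In $U^\ell$, close each maximal path of $a$ into a cycle, and do the same for $b$. The two buds at the ends of such a path are consecutive buds of a contour, so the genus does not change. We obtain a union $M'$ of $c$ maps. Let $g$ be the sum of their genera. Each component of $U$ has at least one contour, so Euler's formula gives
\begin{equation}\label{eq_genus}
2g\le m(U)-n+c .
\end{equation}
Now take the connected sum at the smallest cell of each component, in any of the $(c-1)!$ cyclic orders. This gives a map $M$ on $[n]$ of genus $g$. Both $\pi_{M'}$ and $\pi_M$ lie in $\cU$.

Let us bound the number of ways in which a given $M$ is obtained. The set of the $c$ chosen cells determines $M'$ and the cyclic order. Given $M'$, the code $U$ is determined by two pieces of information:
\begin{itemize}
\item the stars of $U^\ell$, with their marks in $U$;
\item the links coming from matched pairs, oriented by their marks.
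\end{itemize}
The latter links form a rooted spanning forest of the dual graph of $M'$. It has one root for each contour of $U$ and one for each path that we closed, hence at most $2\eps n$ roots. By Lemma~\ref{lem_trees}, the total number of possibilities is at most
\[
e^{\kappa(\eps)n}\,\eta^{-2\eps n}\,e^{n(\h(\mu)+\delta)}\le e^{n(\h(\mu)+2\delta)}.
\]
Using~\eqref{eq_genus} and the bound $(c-1)!\,n^{-c}\ge e^{-\delta n}$, valid for $c\le\eps n$ and $n$ large, we obtain
\[
(n-1)!\sum_g\frac{N_{n,g}(\cU)}{n^{2g}}\ \ge\ e^{-n(\h(\mu)+2\delta)}\sum_{U:\ \pi_U\in\cW}(c-1)!\,n^{\,n-m(U)-c}\ \ge\ e^{-n(\h(\mu)+3\delta)}\,n!\,W_n(\cW).
\]
There are at most $n$ values of $g$, so the second item of Lemma~\ref{lem_codes} gives the result, with $4\delta$ in place of $\delta$. If $\nu$ is bounded, we only use forests $U$, and then $g=0$.
\end{proof}

\section{From maps to codes}

Cutting a map along a spanning tree of $G^*$ gives a proper code, but a positive proportion of its parentheses may have a long range. The local structure of the code then does not determine that of the map. The next lemma repairs this, uniformly over all maps and trees.

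\begin{lem}\label{lem_surgery}
For every $\eps>0$ there is $\ell$ with the following property. Let $M$ be a map with $n$ cells and genus $g$, and let $T$ be a spanning tree of $G^*$. There is a proper code $U$, obtained by cutting links of $M$, such that:
\begin{enumerate}
\item all ranges are at most $\ell$, and $\overline U$ is $M$ with at most $\eps n$ links cut into stars;
\item each component of $U$ has exactly one contour;
\item the set of links cut in $U$ differs from $T$ in at most $\eps n$ links.
\end{enumerate}
If $g/n$ is small enough in terms of $\eps$, we can also require that the components of $U$ are trees with at most $\ell$ cells.
\end{lem}

\begin{proof}
Let $\eps_1=\eps/20$. Choose $r$ such that $R=(1+\eps_1/4)^r$ satisfies $(4r+1)/R\le\eps_1$. Then choose $\ell\ge4R$ such that $4(2r+1)/\ell\le\eps_1$.

\emph{Step 1: removing the thin parts.}
Suppose there is a nonempty set $A$ of at most $R$ remaining cells which is joined to the other remaining cells by at most $\eps_1|A|$ links. Cut these links into stars and set $A$ aside. Repeat as long as possible. In total we cut at most $\eps_1n$ links.

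Each component of the resulting ribbon graph is either \emph{small}, with at most $R$ cells, or \emph{large}. In a large component, every nonempty set $A$ of at most $R$ cells has at least $\eps_1|A|/4$ outer neighbours. Hence every ball of radius $r$ in it has at least $R$ cells.

Cutting a link acts on the dual graph by contracting an edge, or by deleting a loop and splitting its vertex in two. In both cases, after dropping that link, we can keep a spanning tree in each dual component by adding or removing at most one other link. So each component $J$ carries a spanning tree $T_J$ of $J^*$, and the union of these trees differs from $T$ in at most $2\eps_1n$ links.

\emph{Step 2: a sparse skeleton.}
Let $J$ be a large component, with $n_J$ cells. We first choose a set $Z$ of at most $4n_J/\ell$ contours such that each component of $T_J\setminus Z$ has total length less than $\ell$. To do so, root $T_J$. Repeatedly pick a vertex whose remaining subtree has total length at least $\ell$ and is minimal with this property, put this vertex in $Z$, and delete the subtree.

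Next, take a maximal set of cells of $J$ at mutual distances greater than $2r$. Their balls of radius $r$ are disjoint, so there are at most $n_J/R$ of them. Every cell is within distance $2r$ of one of them, so they can be connected by a tree of paths of length at most $4r+1$. For each $z\in Z$, add a path of length at most $2r$ joining this tree to a cell with a side on $z$. We get a connected set $X$ of cells with
\[
|X|\le(4r+1)\frac{n_J}R+(2r+1)\frac{4n_J}\ell\le2\eps_1n_J .
\]
Two consecutive links around a cell are incident to a common contour. So the links incident to $X$ form a connected subgraph of $J^*$, and this subgraph contains $Z$. Let $T_J^0$ be a spanning tree of it. It has at most $8\eps_1n_J$ links. Extend $T_J^0$ to a spanning tree $T'_J$ of $J^*$, using only links of $T_J$.

For a small component, we take $T'_J=T_J$, and $T^0_J$ is any single vertex.

\emph{Step 3: the code.}
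Cut all links of the trees $T'_J$. Each component stays connected and now has one contour. Mark the links of $T_J^0$ with stars. The other links of $T'_J$ form a forest rooted at the vertices of $T_J^0$, which we mark with parentheses.

Let $e\in T'_J\setminus T_J^0$ with $J$ large. The part of $T'_J-e$ which does not contain $T_J^0$ is a subtree of $T_J$ avoiding $Z$, so the range of $e$ is less than $\ell$. If $J$ is small, the ranges are at most $4R\le\ell$. At most $9\eps_1n$ links are cut into stars, and the set of cut links differs from $T$ in at most $19\eps_1n$ links. This proves the three items.

If $g/n$ is small, we replace Step 1 as follows. A graph with $n$ vertices, bounded degrees and genus $g$ can be made planar by deleting $O(\sqrt{gn})$ edges~\cite{DV95}. It can then be split into components with at most $R$ vertices by deleting $O(n/\sqrt R)$ more edges~\cite{LT80}. At most $g$ of these components have positive genus as ribbon graphs, and we cut all their links. If $R$ is large and $g/n$ is small enough, we have cut at most $\eps_1n$ links. Now all components are small and have genus $0$. After Step 3 they have one contour each, so they are trees.
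\end{proof}

The stars may be glued in superexponentially many ways. This is exactly compensated by the weight in $W_n$.

\begin{lem}\label{lem_stars}
Let $U$ be a proper code with $n$ cells and $2k\le2n$ stars, in which each component has one contour. There are at most $C^{k}\,n^{2g+n-m(U)}$ ways to glue the stars of $\overline U$ in pairs so as to obtain a connected map of genus $g$.
\end{lem}

\begin{proof}
If $k=0$ and such a map exists, then $U$ is connected, $m(U)=n+2g-1$, and the bound holds. Assume $k\ge1$, and let $c$ be the number of components of $U$.

Given a gluing, let $U^+$ be obtained from $U$ by gluing only the stars. Parentheses are matched inside components, so $U^+$ is connected. It is a ribbon subgraph of the final map, so its genus $g^+$ is at most $g$. Replace each component of $U$ by a single vertex carrying its stars in contour order. This gives a map $\Gamma$ with $c$ vertices and $k$ edges, whose faces are the contours of $U^+$. Comparing the two Euler formulas, the genus $j$ of $\Gamma$ satisfies
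\[
2j+c=2g^++n-m(U)\le2g+n-m(U).
\]
The gluing is determined by a rooted version of $\Gamma$, a bijection between its vertices and the components of $U$, and the position of the first star around each vertex. By~\eqref{eq_crude}, for each $j\le k$ there are at most $C^kk^{2j}\cdot c!\cdot4^k\le(4C)^kn^{2j+c}$ possibilities. We conclude by summing over $j$ and increasing $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_encode}]
We may assume that $\cV$ is closed. Take $\eps$ small, and let $\ell$ be given by Lemma~\ref{lem_surgery}. Let $\cU$ be a small neighbourhood of $\mu$ in $\cP$. We require that every $M$ with $\pi_M\in\cU$ satisfies $\tau(M)\ge e^{n(\h(\mu)-\delta)}$, and that its empirical law lies in $\cV$ after any $\eps n$ links are cut into stars. If $\theta(\mu)=0$, we also require that the last part of Lemma~\ref{lem_surgery} applies to such $M$ for $n$ large.

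Let $\cK$ be the set of $\nu\in\cC$ with $\overline\nu\in\cV$ which are supported on proper codes with ranges at most $\ell$. If $\theta(\mu)=0$, we also ask these codes to be trees with at most $\ell$ cells. Closure is continuous on codes with ranges at most $\ell$, so $\cK$ is closed.

There are infinitely many $n$ such that $N_{n,g}(\cU)\ge n^{2g}e^{n(\Sigma(\mu)-\delta)}$ for some $g$. Apply Lemma~\ref{lem_surgery} to each pair $(M,T)$, where $M$ is such a map on $[n]$ and $T$ is a spanning tree of $G^*$. This gives a code $U$ with $\pi_U\in\cK$. Given $U$, the number of possible $M$ is bounded by Lemma~\ref{lem_stars}. Given $U$ and $M$, there are at most $e^{\kappa(\eps)n}$ possible trees $T$. For $\eps$ small, we get
\[
(n-1)!\,N_{n,g}(\cU)\,e^{n(\h(\mu)-\delta)}\le e^{\delta n}\sum_{U:\ \pi_U\in\cK}n^{2g+n-m(U)}=e^{\delta n}\,n^{2g}\,n!\,W_n(\cK).
\]
By Lemma~\ref{lem_codes}, some $\nu\in\cK$ has $\B(\nu)\ge\Sigma(\mu)+\h(\mu)-4\delta$. This value is finite, so $\nu$ is supported on trees and is admissible.
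\end{proof}

For maps of the plane, a uniform spanning tree needs no repair. We use three known results.
\begin{itemize}
\item[(a)] If finite connected networks converge locally, their uniform spanning trees converge jointly with them to the wired uniform spanning forest of the limit~\cite[Proposition 7.1]{AL07}.
\item[(b)] A $1$-Lipschitz function of the edge set of a uniform spanning tree with $k$ edges deviates from its mean by more than $t$ with probability at most $2e^{-t^2/8k}$~\cite{PP14}.
\item[(c)] In a one-ended unimodular random graph, almost surely all trees of the wired uniform spanning forest are one-ended. See~\cite{Hut18} for the transient case and~\cite{vEH24} for the recurrent case.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm_formula}]
The radial graph of a map of the plane is one-ended, and it is unimodular when rooted at a vertex with the inverse degree bias. By (c), each link of the wired forest has finitely many descendants, so the forest defines a code. Its law is $\nu_\mu$. This code is proper and its closure is the original map, so it is connected. A cycle in it would enclose a finite tree of the forest, which is impossible. Hence $\nu_\mu$ is admissible with $\overline{\nu_\mu}=\mu$, and~\eqref{eq_general} gives $\Sigma(\mu)\ge\B(\nu_\mu)-\h(\mu)$.

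For the converse, let $M$ be a finite map and $T$ a spanning tree of $G^*$. Root $T$ so that the descendants of each link carry at most half of the total contour length, and let $U(M,T)$ be the associated code. It has $n+2g-1$ links, and it determines $M$ and $T$.

Suppose that $\pi_M\to\mu$ and that $T$ is uniform. By (a) and (b), the empirical law of $M$ marked by $T$ converges in probability to that of $\mu$ marked by the wired forest. In the limit, every link of the forest cuts off a finite subtree, and this subtree determines the marks. So $\pi_{U(M,T)}\to\nu_\mu$ in probability.

Therefore, for each closed neighbourhood $\cK$ of $\nu_\mu$ and each $\delta>0$, there is a neighbourhood $\cU$ of $\mu$ such that, for $n$ large and all $g$,
\[
\tfrac12\,(n-1)!\,N_{n,g}(\cU)\,e^{n(\h(\mu)-\delta)}\le n^{2g-1}\,n!\,W_n(\cK).
\]
We conclude by Lemma~\ref{lem_codes} and the upper semicontinuity of $\B$.
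\end{proof}

\section{Prescribed degrees and Gibbs measures}

\begin{proof}[Proof of Theorem~\ref{thm_faces}]
A law outside $\cP_{\theta,\alpha}$ has a neighbourhood that eventually contains the empirical law of none of our maps. So the upper bound follows from compactness as before.

For the lower bound we use the following observation. Let $(k_j)$ be a nonzero finitely supported sequence of nonnegative integers with $\sum_j(j-1)k_j\ge p-1$. Then a face of degree $2p$ can be subdivided into exactly $k_j$ faces of degree $2j$ for all $j$. Indeed, add pendant edges until its half-degree is $1+\sum_j(j-1)k_j$, and then cut off the faces one by one with chords.

Fix $\mu\in O\cap\cP_{\theta,\alpha}$ with $\Sigma(\mu)>-\infty$, and $j_0\ge2$ with $\alpha_{j_0}>0$. Take $\delta$ small, then $\eps$ much smaller than $\delta$, and then $K\ge j_0$ with $\sum_{j>K}j\alpha_j<\eps$. Call $j$ \emph{good} if $j\le K$ and $\alpha_j>0$. Let $n'=\lfloor(1-\delta)n\rfloor$ and $g'=\lfloor(1-\delta)g\rfloor$.

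By Theorem~\ref{thm_main}, there are at least $(n')^{2g'}e^{n'(\Sigma(\mu)-\delta)}$ maps with $n'$ cells and genus $g'$ whose empirical law is as close to $\mu$ as we wish. In particular, for each good $j$ we may assume that they have $(1\pm\eps)(1-\delta)\alpha_jn$ faces of degree $2j$. Their other faces then have total half-degree at most $3\eps n$.

Pad such a map with a one-face map of genus $g-g'$ having $2(g-g')+1$ cells. The face created by the sum has half-degree $p\le2\theta\delta n+4\eps n$. Subdivide every other face whose half-degree is not good into as few faces of degree $2j_0$ as possible. This creates at most $3\eps n$ faces.

Let $k_j$ be the number of faces of degree $2j$ that are still missing from $\mathbf f$, not counting the face created by the sum. For $\eps$ small and $n$ large, all the $k_j$ are nonnegative, and
\[
\sum_j(j-1)k_j\ge\delta n\sum_j(j-1)\alpha_j-O(\eps n)\ge p ,
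\]
since $2\theta<\sum_j(j-1)\alpha_j$. So we can subdivide the face created by the sum into the missing faces.

The result has genus $g$ and face degrees $\mathbf f$. It has at most $\delta n+1$ new cells, so its empirical law is in $O$ for $\delta$ small. The subdivisions are undone by specifying the added edges, in at most $e^{\kappa(\delta)n}$ ways. We apply~\eqref{eq_pad} and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gibbs}]
The weight of $M$ is $\exp(n\int\Phi\,\mathrm d\pi_M)$ and $\cP$ is compact. So the first item follows from Theorem~\ref{thm_main} and Varadhan's lemma. The limit is finite by~\eqref{eq_crude} and the lower bound on one-face maps.

The function $P$ is convex and $1$-Lipschitz on the separable Banach space $C(\Omega)$, and every maximizer is a subgradient of $P$. By Mazur's theorem~\cite{Phe93}, $P$ is G\^ateaux differentiable on a dense $G_\delta$ set, and there the maximizer is unique. Maximizers have finite entropy, so they are supported on infinite planar maps. It remains to show that their degrees are finite for generic $\Phi$.

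Let $\psi_K\in C(\Omega)$ be the indicator of the event $\max(\ell_a,\ell_b,\ell_{ab})>3K+3$. We claim that, for every $\Phi$ and every $t>0$,
\begin{equation}\label{eq_chop}
P(\Phi-t\psi_K)\xrightarrow[K\to\infty]{}P(\Phi).
\end{equation}
The left-hand side is at most $P(\Phi)$. For the other direction, start from a map with $n'=\lfloor(1-\delta)n\rfloor$ edges and genus $\lfloor\theta n'\rfloor$. At each vertex of degree more than $K$, split the edges into consecutive groups of size $K$, the last one being possibly smaller. Move each group to a new vertex, joined to the old one by a new path of length two. Then, in each face of degree more than $2K$, cut off in the same way consecutive groups of at most $2K$ sides, using new paths of length two.

This adds $O(n/K)$ edges and preserves the genus. It is undone by specifying the new edges, and afterwards $\psi_K$ vanishes at all the old edges. For $K$ large,~\eqref{eq_padcond} allows us to pad the result to $n$ edges and genus $\lfloor\theta n\rfloor$. Since $\Phi$ is uniformly continuous,~\eqref{eq_pad} gives $\liminf_KP(\Phi-t\psi_K)\ge P(\Phi)-\kappa(\delta)$. This proves~\eqref{eq_chop}.

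For $j\ge1$, let $D_j$ be the set of $\Phi$ such that, for some $K$, all maximizers satisfy $\int\psi_K\,\mathrm d\mu<1/j$. If $\Phi_i\to\Phi$, any limit of maximizers for the $\Phi_i$ is a maximizer for $\Phi$, so $D_j$ is open. A maximizer $\mu$ for $\Phi-t\psi_K$ satisfies
\[
t\int\psi_K\,\mathrm d\mu\le P(\Phi)-P(\Phi-t\psi_K).
\]
By~\eqref{eq_chop}, we have $\Phi-t\psi_K\in D_j$ for $K$ large. Since $t$ is arbitrary, $D_j$ is dense. For $\Phi\in\bigcap_jD_j$, all maximizers have finite degrees, and we intersect this $G_\delta$ set with the previous one.

Finally, the law of $M_n^\Phi$ is invariant under uniform rerooting, so convergence of its empirical law implies convergence in distribution.
\end{proof}

\end{document}
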